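\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\textbf{The flow of two falling balls mixes exponentially}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two point masses that fall along a vertical half-line and collide elastically with each other and with the floor. We prove that, whenever the lower ball is the heavier one, correlations of H\"older observables decay exponentially in continuous time. No mass ratio is excluded, and nothing is assumed about the complexity of the singularities. Both the range of masses and the type of decay are optimal. B\'alint and N\'emedy Varga had obtained superpolynomial decay for almost every mass ratio in some interval. The proof combines a counting argument, which shows that expansion always beats cutting, with an oscillatory integral estimate that comes from an invariant contact form.
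\end{abstract}

\section*{Introduction}

Few mechanical systems are known to mix exponentially in their physical time. Collisions cut unstable curves into pieces, and along the orbits there is neither expansion nor contraction. Here we overcome both difficulties for the simplest hyperbolic system of colliding particles in a gravitational field.

The system of falling balls is due to Wojtkowski \cite{W}, who studied its Lyapunov exponents. For two balls, with masses $m$ (below) and $1-m$ (above), it is ergodic when $m>1/2$, by the work of Chernov \cite{C} and of Liverani and Wojtkowski \cite{LW}. For more balls see Sim\'anyi \cite{S}. B\'alint, Borb\'ely and N\'emedy Varga \cite{BBNV} constructed a Young tower for $m$ in an open interval $I_0$ containing $0.74$, and deduced polynomial decay of correlations for the collision map. Their rate was sharpened by B\'alint and Kom\'alovics \cite{BK}. For other values of $m$ the construction in \cite{BBNV} is conditional on subexponential complexity of the singularities.

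In continuous time, the strongest result known to us is that of B\'alint and N\'emedy Varga \cite{BNV}. They prove rapid mixing, that is, superpolynomial decay for observables that are smooth along the flow, for almost every $m\in I_0$. Under the complexity hypothesis they reach almost every $m\in[2/3,1)$. Their method is to verify a Diophantine condition on periods and to apply a theorem of Melbourne \cite{M}.

Exponential bounds for hyperbolic flows rest on the cancellation mechanism of Dolgopyat \cite{D}, which Liverani \cite{L} adapted to contact Anosov flows. Baladi and Liverani \cite{BL} treated piecewise hyperbolic contact flows with finitely many pieces and bounded derivatives, under a complexity assumption. Baladi, Demers and Liverani \cite{BDL} treated Sinai billiards with finite horizon. Neither theorem covers the falling balls, whose uniformly hyperbolic return map has infinitely many branches and unbounded derivative. For contact flows over Young towers with exponential tails, the methods of \cite{M,BBM} give rapid mixing.

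We prove that the flow of two falling balls mixes exponentially if and only if $m>1/2$. There are three ingredients.

First, the flow is a contact flow. The canonical one-form is not invariant, which is why \cite{BNV} turns to periodic orbits. However, the scaling symmetry $(q,v)\mapsto(c^2q,cv)$ provides the invariant form $\sum_i m_i(v_i\,dq_i-2q_i\,dv_i)$, where $m_i,q_i,v_i$ are the masses, heights and velocities. We use it only through an explicit identity, Lemma \ref{action}.

Second, the complexity hypothesis is not needed. A short curve can be cut twice in quick succession only near a finite set of points, and injectivity bounds the number of pieces that are cut there at any one time. The closest earlier result is the expansion estimate of De Simoi and T\'oth \cite{DT} for dispersing billiards with corners.

Third, we obtain the cancellation on a tower, with no regularity of the invariant foliations. As in \cite{L}, we gain a power of the frequency in logarithmic time. Apart from the contact form and the invariant area, the main input is that unstable curves have bounded curvature and do not cross.

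Section \ref{s:setup} describes the system and Section \ref{s:results} states the results. Section \ref{s:regen} constructs a symbolic model for every $m>1/2$, and Section \ref{s:decay} proves exponential mixing. Section \ref{s:sharp} shows that the result is sharp. Three elementary lemmas are proved in the Appendix.

\section{Setup and notations}\label{s:setup}

Let $m\in(0,1)$ and let the gravitational acceleration be $1$. We write $\Phi^t$ for the flow on the energy surface
\[
\mathcal M=\bigl\{0\le q_1\le q_2,\ \ m(q_1+v_1^2/2)+(1-m)(q_2+v_2^2/2)=1/2\bigr\}\subset\mathbb R^4,
\]
and $\tilde\mu$ for the normalized Liouville measure. The letters $C,c$ denote positive constants. They may depend on $m$ and, later, on a H\"older exponent.

We use the Poincar\'e section $M$ of \cite{BBNV,BNV}: the lower ball leaves the floor, and its next collision is with the upper ball. On $M$ put
\[
u=v_1,\qquad \xi=u^2/2,\qquad w=v_1-v_2,\qquad U=\sqrt{(1-mu^2)/(1-m)}.
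\]
Then $2q_2=U^2-(u-w)^2$. The balls meet before the next bounce exactly when $0<q_2<2uw$, and they do so at time $t_0=q_2/w$. Thus
\[
M=\{x=(\xi,w):\ 0<\xi<1/(2m),\ |U-u|<w<U+u\}.
\]
Let $T$ be the return map and $\tau$ the return time. Primes mark quantities evaluated at $Tx$. If the lower ball bounces $k$ times, the last bounce included, then
\begin{gather}
\xi'=1-\xi-aw^2,\qquad w'=2ku'-w,\qquad a=(1-m)(2m-1),\label{map}\\
\tau=2mw+(u-w)-(u'-w').\label{roof}
\end{gather}
These are the formulas of \cite{BNV} with $h=m\xi$, $z=-w$ and $n=k-1$. The flow is the suspension of $T$ with the bounded roof function $\tau$, and $T$ preserves the normalized area $\mu$.

The \emph{symbol} $k\in\mathbb N=\{1,2,\dots\}$ of $x$ is the integer nearest to $\kappa=(w+U')/(2u')$. Put
\[
R_k=\{x\in M:|\kappa-k|<1/2\},\qquad S_k=\{x\in M:\kappa=k+1/2\}.
\]
Time reversal induces the involution $\iota(\xi,w)=(\xi',w)$ of $M$. The set
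\[
D_k=\iota(R_k)=\{x\in M:(2k-1)u<w+U<(2k+1)u\}
\]
is invariant under $w\mapsto 2ku-w$. Hence $T(R_k)=D_k$, the map $T$ is injective, and $T|_{R_k}$ extends to a homeomorphism $\overline{R_k}\to\overline{D_k}$. Moreover $\iota(S_k)=\{w=(2k+1)u-U,\ ku<U<(k+1)u\}$, so the sets $\overline{S_k}$ are disjoint compact arcs. As $(2k+1)u'>\max(u',U')\ge1$, we have
\begin{equation}\label{size}
2/3\le w+w'=2ku'\le C.
\end{equation}

Let $x,\tilde x\in R_k$, and let $\Delta$ denote the value of a quantity at $x$ minus its value at $\tilde x$. By \eqref{map},
\begin{equation}\label{diff}
\Delta\xi'=-\Delta\xi-A\,\Delta w,\qquad \Delta w'=B\,\Delta\xi'-\Delta w,
\end{equation}
where $A=a(w+\tilde w)$ and $B=4k/(u'+\tilde u')$.

\emph{From now until Section \ref{s:sharp}, except in Theorem \ref{sharp}, we assume $m>1/2$.} Then $a>0$ and $\max(1,ck^2)\le B\le6k^2$. We use the following result without proof.

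\begin{thm}[\cite{C,LW}]\label{ergodic}
For every $m\in(1/2,1)$ the flow $(\Phi^t,\tilde\mu)$, and hence the map $(T,\mu)$, is ergodic.
\end{thm}

For a word $\omega=k_0\dots k_{n-1}$ of length $|\omega|=n$, define the open sets $R_\omega=\bigcap_jT^{-j}R_{k_j}$ and $D_\omega=T^nR_\omega$. The sets $D_\omega$ with a given $|\omega|$ are disjoint. The \emph{itinerary} of $x$ is the sequence of the symbols of $T^jx$, $j\ge0$.

\begin{lem}\label{hyp}
There is $\theta_0<1$ with the following properties.
\begin{enumerate}
\item[(a)] Suppose that $x,\tilde x$ have the same symbols at times $-n,\dots,-1$. If $\Delta\xi\,\Delta w\le0$, or if they also have the same symbols at times $0,\dots,n-1$, then $|x-\tilde x|\le C\theta_0^n$.
\item[(b)] If $x,\tilde x$ have the same itinerary, then $\Delta\xi'\,\Delta w\ge0$ and $|T^nx-T^n\tilde x|\le C\theta_0^n|x-\tilde x|$ for all $n\ge0$.
\end{enumerate}
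\end{lem}

A \emph{chain} is a subset of $M$ that is totally ordered by the coordinatewise order. As functions of $(\xi',w)$, both $\kappa$ and $-w'$ decrease in $\xi'$ and increase in $w$, while $\xi'$ decreases in $\xi$ and in $w$. Therefore $\kappa$ is strictly increasing along chains. In particular a chain meets $S_k$ at most once. Also, $T$ maps chains in $R_k$ to chains.

An \emph{unstable curve} is a $C^2$ graph $W=\{\xi=\gamma(w)\}\subset M$ over an open interval, its \emph{domain}, such that
\[
0\le\dot\gamma\le1,\qquad \beta:=\dot\gamma+2aw\ge\beta_0,\qquad|\ddot\gamma|\le C_0.
\]
Lengths and densities on unstable curves refer to $dw$. The distance between two curves over an interval is $\sup|\gamma-\tilde\gamma|$. For $|\omega|=n$ put $W_\omega=T^n(W\cap R_\omega)$. Let $\Lambda_\omega=|dw_n/dw|$ be the expansion along $W\cap R_\omega$, where $w_n$ is the coordinate on $W_\omega$.

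\begin{lem}\label{curves}
For suitable $\beta_0,C_0,c_0>0$, every nonempty $W_\omega$ is an unstable curve. We have $\Lambda_k=1+4k^2\beta/(w+w')\le Ck^2$, and both $\Lambda_k$ and $1+B\beta_0$ are at least $1+c_0k^2$. The function $\log\Lambda_\omega$ is Lipschitz in $w_n$, uniformly in $W$ and $\omega$.
\end{lem}

We put $\lambda=1+c_0$. By expansion, distinct points of an unstable curve cannot have the same itinerary.

\section{Statement of results}\label{s:results}

Velocities jump at collisions, so we choose a class of observables that allows jumps. For a bounded measurable $f$ on $\mathcal M$, let $f_x(t)=f(\Phi^tx)$ if $0\le t<\tau(x)$, and $f_x(t)=0$ otherwise. For $\eta\in(0,1/2]$ let $\|f\|_\eta$ be the least $K$ such that $|f|\le K$ and
\begin{gather*}
\|f_x(\cdot+t)-f_x\|_{L^1(\mathbb R)}\le K|t|^\eta,\\
\|f_x-f_{\tilde x}\|_{L^1(\mathbb R)}\le K\bigl(|x-\tilde x|+|Tx-T\tilde x|\bigr)^\eta
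\end{gather*}
for all $t$, all $k$ and all $x,\tilde x\in R_k$.

\begin{lem}\label{obs}
If $f$ is a $2\eta$-H\"older function of $(q_1,q_2,v_1,v_2)$, then $\|f\|_\eta$ is at most a constant times its H\"older norm. The same holds for the class $C^{1,\eta}$ of \cite{BNV}, whose elements are $\eta$-H\"older in $x$ and $C^1$ in $t$ in the suspension coordinates $(x,t)$.
\end{lem}

\begin{defi}
Let $\cC_{f,g}(t)=\int f\cdot g\circ\Phi^t\,d\tilde\mu-\int f\,d\tilde\mu\int g\,d\tilde\mu$. The flow is \emph{exponentially mixing} if for every $\eta\in(0,1/2]$ there are $C,c>0$ such that, for all $f,g$ and all $t\ge0$,
\[
|\cC_{f,g}(t)|\le C\|f\|_\eta\|g\|_\eta\,e^{-ct}.
\]
\end{defi}

\begin{thm}\label{main}
The flow of two falling balls is exponentially mixing for every $m\in(1/2,1)$.
\end{thm}

Neither the range nor the type of decay can be improved. Let $\cC^*(t)$ be the supremum of $|\cC_{f,g}(t)|$ over all $f,g$ of Lipschitz norm at most $1$ on $\mathcal M$.

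\begin{thm}\label{sharp}
If $m>1/2$, then $\cC^*(t)\ge ce^{-Ct}$. If $m=1/2$, the flow is not ergodic. If $m<1/2$, then $\cC^*(t)\ge ct^{-3}$ for $t\ge1$, and the flow is not rapid mixing in the sense of \cite{BNV}.
\end{thm}

\section{Regeneration of unstable curves}\label{s:regen}

\subsection{Outline of the strategy}

We represent the itinerary of a typical point as a concatenation of independent, identically distributed words. For a measure $\nu$ on sequences of symbols, let $\alpha_*\nu$ be its image under prefixing by the word $\alpha$.

\begin{prop}\label{renewal}
There exist a set $\cN$ of unstable curves with a common domain $J$, a compact interval $J'\subset J$, a probability measure $\nu$ on sequences of symbols, and a set $\cA$ of nonempty words with probabilities $p_\alpha>0$, such that:
\begin{enumerate}
\item[(a)] $\nu=\sum_{\alpha\in\cA}p_\alpha\,\alpha_*\nu$, and $\sum p_\alpha e^{\sigma|\alpha|}<\infty$ for some $\sigma>0$.
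\item[(b)] Every $V\in\cN$ carries a probability density, bounded by $C$ and supported over $J'$, under which the itinerary has law $\nu$.
\item[(c)] If $V\in\cN$ and $\alpha\in\cA$, then $V_\alpha$ contains an element of $\cN$.
\item[(d)] $\cN$ contains a curve $W$ and all its small translates in the $\xi$ direction.
\end{enumerate}
\end{prop}

This is a version of Young's tower \cite{Y} with an independent base, as in \cite{K,CDKM}. We build it directly, because we need the geometric information in (b) and (c). The new step is Proposition \ref{expansion}, which yields a growth lemma for every $m$. We then show that nearby curves share a fixed measure on itineraries, and finally we decompose that measure into copies of itself. These two steps follow ideas of \cite{Y} and of the coupling method, see \cite[Chapter 7]{CM}. As in \cite{CCL}, curves are matched along transversals instead of stable manifolds.

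\subsection{Expansion beats cutting}

Give the symbol $k$ the weight $G(k)=(1+c_0k^2)^{-1}\le\lambda^{-1}$, and give a word the product of the weights of its symbols. Thus $1/\Lambda_\omega\le G(\omega)$. Let $Z=\sum_kG(k)<\infty$.

\begin{prop}\label{expansion}
There are $N\ge1$ and $\delta>0$ such that every unstable curve $W$ of length at most $\delta$ satisfies
\[
\sum_{|\omega|=N,\ W_\omega\ne\emptyset}G(\omega)\le\frac14.
\]
\end{prop}

\begin{proof}
\emph{Step 1: finite sets.} For every nonempty word $\omega$, the set $M\cap\partial D_\omega$ lies in finitely many chains. Indeed, $M\cap\partial D_k$ lies on the increasing curves $w=(2k\pm1)u-U$. The general case follows by induction, since $D_{\omega k}=T(D_\omega\cap R_k)$ gives
\[
\partial D_{\omega k}\subset\partial D_k\cup T(R_k\cap\partial D_\omega).
\]
Consequently $\overline{S_k}\cap\partial D_\omega$ is finite for all $k$ and $\omega$.

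\emph{Step 2: constants.} The words of length $n$ that contain a symbol larger than $K$ have total weight at most
\[
E(n,K)=nZ^{n-1}\sum_{k>K}G(k).
\]
Choose $L$ with $Z\lambda^{1-L}\le1/4$, and then $K$ with $E(L,K)\le1/4$. Put $S=\bigcup_{k\le K}\overline{S_k}$. Let $P$ be the union of the sets $S\cap\partial D_\alpha$ over the nonempty words $\alpha$ of length at most $L$ with symbols at most $K$. This is a finite set. Choose a multiple $N$ of $L$ so large that the relations $Z_0=1$ and
\begin{equation}\label{recursion}
Z_{j+L}\le\tfrac12Z_j+3L|P|Z^L\lambda^{-j}\qquad(0\le j\le N-L)
\end{equation}
force $Z_N\le1/8$. Finally choose $K'\ge K$ with $E(N,K')\le1/8$. Define the finite set $P'\supset P$ like $P$, with the same $S$, but using words of length at most $N$ with symbols at most $K'$.

Let $\cT$ be the tree of the words $\omega$ of length at most $N$, with symbols at most $K'$, for which $W_\omega\neq\emptyset$. Let $Z_j$ be the total weight of its words of length $j$. It suffices to prove \eqref{recursion} for small $\delta$. Note that the diameters of the curves $W_\omega$, $\omega\in\cT$, tend to zero uniformly with $\delta$.

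\emph{Step 3: double forks are rare.} Call $\omega$ a \emph{fork} if $\omega k\in\cT$ for at least two symbols $k\le K$. In that case $W_\omega$ meets $S$. Call a fork \emph{double} if it has the form $\omega\alpha$, where $\omega$ is a fork, $1\le|\alpha|<L$, and the symbols of $\alpha$ are at most $K$. We claim that there are at most $3|P|$ double forks of each length.

If $\omega$ is a fork, then $W_\omega\cap R_k$ is a proper subarc of $W_\omega$, so it has an endpoint outside $R_k$. Hence $W_{\omega k}$ has an endpoint outside $D_k$. Moreover, if a curve $V$ has an endpoint outside $D_\alpha$, then $V\cap R_k$ has an endpoint outside $D_\alpha\cap R_k$. By induction, every nonempty $W_{\omega\alpha}$ has an endpoint on $\partial D_\alpha$. The curve of a double fork also meets $S$. By compactness, if $\delta$ is small, it meets $S$ inside any prescribed neighbourhood of $P$.

Consider the points of $P$ and the components of $S\setminus P'$ adjacent to them. These are at most $3|P|$ connected sets, and they cover a neighbourhood of $P$ in $S$. If one of them meets $D_\omega$ for a nonempty $\omega\in\cT$, then it is contained in $D_\omega$, because it is either a point or disjoint from $\partial D_\omega$. So it meets at most one such $D_\omega$ for each length $|\omega|$. Since $W_\omega\subset D_\omega$, the claim follows.

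\emph{Step 4: the recursion.} At most $3L|P|$ words of length $j$ have a double fork among their descendants of length less than $j+L$. Their contribution to $Z_{j+L}$ is at most $3L|P|\lambda^{-j}Z^L$.

Let $\omega\in\cT$ be any other word of length $j$. Among the words $\omega\alpha\in\cT$ with $|\alpha|<L$ and all symbols of $\alpha$ at most $K$, there is at most one fork. Indeed, of two forks either one descends from the other, or their last common ancestor is a fork, and both cases produce a double fork. Therefore the continuations $\alpha$ of length $L$ with symbols at most $K$ are determined by their symbol at one fixed position. Their total weight is at most $Z\lambda^{1-L}\le1/4$. The other continuations weigh at most $E(L,K)\le1/4$. This proves \eqref{recursion}.
\end{proof}

For a density $\rho$ on $W$, let $\rho_\omega=\rho/\Lambda_\omega$ be its push-forward to $W_\omega$, extended by zero to a function on $\mathbb R$. Put
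\[
\cV_n(\rho)=\sum_{|\omega|=n}\Var\rho_\omega,
\]
where $\Var$ is the total variation on $\mathbb R$. Multiplying a compactly supported function by the indicator of an interval does not increase its variation. The growth lemma now takes the form of a Lasota--Yorke inequality.

\begin{lem}\label{growth}
There are $C_1$ and $\vartheta<1$ such that, for all $W,\rho,n$ and $j$,
\[
\cV_{n+j}(\rho)\le C_1\vartheta^j\cV_n(\rho)+C_1\|\rho\|_1.
\]
\end{lem}

\begin{proof}
By summing over the curves $W_\omega$ we may assume $n=0$. Lemma \ref{curves} gives $|d\Lambda_\omega^{-1}/dw|\le C$, so
\[
\Var\rho_\omega\le G(\omega)\Var\rho+C\int_{W\cap R_\omega}|\rho|.
\]
In particular $\cV_1(\rho)\le Z\cV_0(\rho)+C\|\rho\|_1$. Partition $\mathbb R$ into intervals $I$ of length $\delta$. Then $\sum_I\Var(1_I\rho)\le2\Var\rho+2\delta^{-1}\|\rho\|_1$. Applying Proposition \ref{expansion} over each $I$, we get $\cV_N(\rho)\le\frac12\cV_0(\rho)+C\|\rho\|_1$. The lemma follows by iteration.
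\end{proof}

\subsection{The common part of nearby curves}

Let $x=(\gamma(w),w)$ and $\tilde x=(\tilde\gamma(\tilde w),\tilde w)$ lie on two unstable curves with the same domain. By \eqref{map},
\begin{equation}\label{twocurves}
-\Delta\xi'=\bar\beta\,\Delta w+(\gamma-\tilde\gamma)(\tilde w),
\end{equation}
where $\bar\beta\ge\beta_0$ is a mean value of $\beta$ on the first curve.

\begin{lem}\label{onestep}
Let $V,\tilde V$ be unstable curves with the same domain, at distance at most $\eps$, where $\eps$ is small. Let $w'$ lie in the domain of $V_k$, at distance at least $\frac12\eps^{1/10}$ from its ends. Then $w'$ lies in the domain of $\tilde V_k$, and the two image curves are within $\eps/\lambda$ at $w'$. The preimages $w,\tilde w$ of $w'$ are at least $\sqrt\eps$ away from the ends of the domain of $V$, and
\[
|w-\tilde w|\le\eps/\beta_0,\qquad|\log\Lambda_k(w)-\log\tilde\Lambda_k(\tilde w)|\le C\sqrt\eps.
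\]
\end{lem}

\begin{proof}
On $D_k$ we have $|w-U|<u\le C/k$ and $U=(1-m)^{-1/2}+O(u^2)$. So $V_k$ has length at most $C/k$. Hence $k\le C\eps^{-1/10}$ and $\Lambda_k\le C\eps^{-1/5}$, and $w$ is at least $c\eps^{3/10}$ away from the ends of $V\cap R_k$.

Let $X(t)=1-\gamma(t)-at^2$, define $\tilde X$ likewise, and put $d=\eps/\beta_0$. Since $\dot X\le-\beta_0$,
\[
X(t+d)\le\tilde X(t)\le X(t-d)\qquad\text{for }|t-w|\le d.
\]
By the monotonicity of $\kappa$ in $(\xi',w)$, the part of $\tilde V$ over $[w-d,w+d]$ lies in $R_k$. By the monotonicity of $w'$, the images of its endpoints lie on opposite sides of $w'$. This gives $\tilde w$.

Now $\Delta w'=0$, so $\Delta w=B\Delta\xi'$ by \eqref{diff}. Then \eqref{twocurves} gives $|\Delta\xi'|\le\eps/(1+B\beta_0)\le\eps/\lambda$. Finally, Taylor's formula with step $\sqrt\eps$ shows that $\gamma-\tilde\gamma$ has derivative $O(\sqrt\eps)$ at $w$. The last assertion follows from the formula for $\Lambda_k$ and from \eqref{size}.
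\end{proof}

Fix a small $\ell_0\le1/(4C_1)$, and then a much smaller $\eps>0$. Put $d_n=(\eps\lambda^{-n})^{1/10}$. Let $W$ be an unstable curve whose domain $J$ has length $\ell_0/2$. Let $\cN_W$ be the set of unstable curves with domain $J$ at distance at most $\eps$ from $W$.

We define open, possibly empty, intervals $J_\omega$ by induction, starting from $J_\emptyset=J$. Take the part of $W_\omega$ over $J_\omega$, intersect it with $R_k$ and apply $T$. Shorten the domain of the resulting curve by $d_{|\omega|}$ at both ends. The result is $J_{\omega k}$.

Let $\Omega_n$ be the set of points $x\in W\cap R_\omega$, $|\omega|=n$, for which $T^nx$ lies over $J_\omega$. These sets decrease to a set $\Omega$. By Lemma \ref{growth},
\begin{equation}\label{loss}
|\Omega_n\setminus\Omega_{n+1}|\le d_n\cV_{n+1}(1_W)\le Cd_n.
\end{equation}
So $|\Omega|\ge\frac34|J|$ for small $\eps$. Let $\nu_W$ be the law of the itinerary of a uniformly distributed point of $\Omega$.

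\begin{lem}\label{common}
Let $V\in\cN_W$.
\begin{enumerate}
\item[(a)] The domain of $V_\omega$ contains $J_\omega$, and there $V_\omega$ is within $\eps\lambda^{-|\omega|}$ of $W_\omega$. The $k$-th branch of $T$ maps the part of $V_\omega$ over $J_\omega$ to a curve whose domain contains the $\frac12d_{|\omega|}$-neighbourhood of $J_{\omega k}$.
\item[(b)] There are densities $1=\phi_0\ge\phi_1\ge\dots\ge0$ on $V$ such that $(\phi_n)_\omega$ vanishes outside $J_\omega$ for $|\omega|=n$, and
\[
\|\phi_{n-1}-\phi_n\|_1\le C\lambda^{-n/10},\qquad\cV_n(\phi_{n-1}-\phi_n)\le C.
\]
Their limit $\phi$ has mass at least $|J|/2$. Under $\phi/\|\phi\|_1$ the itinerary has law $\nu_W$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{onestep} by induction. For (b), put $c_n=\prod_{j<n}(1-d_j)$. Define $\phi_n$ by
\[
(\phi_n)_\omega=c_n1_{J_\omega}/\Lambda_\omega\qquad(|\omega|=n),
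\]
where $\Lambda_\omega$ is the expansion along the \emph{reference} curve $W$, as a function of $w_n$. By Lemmas \ref{curves} and \ref{onestep}, on $J_{\omega k}$ we have
\[
(\phi_n)_{\omega k}\ge(1-Cd_n^5)\,c_n/\Lambda_{\omega k}\ge(\phi_{n+1})_{\omega k}.
\]
So the sequence decreases. We have $\|\phi_n\|_1=c_n|\Omega_n|$ and $\cV_n(\phi_n)\le\cV_n(1_W)\le C$. Together with \eqref{loss} and Lemma \ref{growth}, this gives the two estimates. Finally, $\phi_n$ gives the set $V\cap R_\omega$ the mass $c_n|\Omega_n\cap R_\omega|$ whenever $n\ge|\omega|$. Hence $\phi$ gives it the mass $c_\infty|\Omega\cap R_\omega|$, and $c_\infty\ge2/3$ for small $\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{renewal}}

A \emph{grid interval} is an interval $(j\ell_0,(j+1)\ell_0)$. A \emph{grid curve} is obtained by restricting an unstable curve over a grid interval to the middle half of that interval. Grid curves exist because $\ell_0$ is small, and their closures lie in $M$. By the Arzel\`a--Ascoli theorem there are finitely many grid curves $W^i$ such that every grid curve is within $\eps/2$ of some $W^i$ with the same domain. We write $\cN^i$, $J^i_\omega$, $\Omega^i_n$, $\Omega^i$, $\nu^i$ for the associated objects. Fix $n_0$ with $\lambda^{-n_0/10}\le1/2$.

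\emph{Step 1: nesting.} Let $|\alpha|\ge n_0$, and suppose that $V\in\cN^j$ is a part of $W^i_\alpha$ with $J^j\subset J^i_\alpha$. Then $J^j_\omega\subset J^i_{\alpha\omega}$ for all $\omega$. This follows by induction from the second statement of Lemma \ref{common}(a), because $d_{|\alpha\omega|}\le\frac12d_{|\omega|}$. Consequently the density $\phi$ on $V$, pulled back to $W^i$, vanishes outside $\Omega^i$.

\emph{Step 2: one round.} Let $\rho\ge0$ be a density on $W^i$. Call it \emph{proper at time $n$} if $n\ge n_0$ and $\cV_n(\rho)\le2C_1\|\rho\|_1$. We decompose such a density, normalized to have mass $1$.

First \emph{discard} its part outside $\Omega^i_n$. The push-forwards of the rest are the functions $1_{J^i_\alpha}\rho_\alpha$, $|\alpha|=n$, and their variations sum to at most $2C_1$. Let $c_{\alpha,I}$ be the essential infimum of $1_{J^i_\alpha}\rho_\alpha$ on the grid interval $I$. The step functions $\sum_Ic_{\alpha,I}1_I$ miss at most $2C_1\ell_0\le1/2$ of the remaining mass. Also $\sum c_{\alpha,I}\le1/\ell_0$.

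If $c_{\alpha,I}>0$, then $I\subset J^i_\alpha$, and the part $V$ of $W^i_\alpha$ over the middle half of $I$ is within $\eps/2$ of some $W^j$. Using Lemma \ref{common}, write
\[
c_{\alpha,I}1_V=c_{\alpha,I}\phi+\sum_{l\ge1}c_{\alpha,I}(\phi_{l-1}-\phi_l).
\]
We say that the pull-back of the first term \emph{regenerates} at time $n$. Its itinerary measure is a multiple of $\alpha_*\nu^j$, and by Step 1 it vanishes outside $\Omega^i$. For $l\ge1$ let $\rho^{(l)}$ be the sum over $\alpha,I$ of the pull-backs of the $l$-th terms of the series. Let $\rho^{(0)}\ge0$ be the part of $\rho$ that is left over. Put $m_l=\|\rho^{(l)}\|_1$.

At least a quarter of the mass of the step functions regenerates. So the discarded and the regenerated mass add up to at least $1/8$, and
\[
\sum_lm_l\le7/8,\qquad m_l\le C\lambda^{-l/10},\qquad\cV_{n+l}(\rho^{(l)})\le C.
\]
By Lemma \ref{growth}, each nonzero $\rho^{(l)}$ is proper at a time $n+t_l$ with $0\le t_l\le l+C(1+|\log m_l|)$. Hence $\sum m_le^{\sigma_*t_l}\le C$ for some fixed $\sigma_*>0$. By H\"older's inequality, for a small $\sigma>0$ independent of $\rho$,
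\begin{equation}\label{round}
\sum_lm_le^{\sigma t_l}\le(7/8)^{1-\sigma/\sigma_*}C^{\sigma/\sigma_*}\le9/10.
\end{equation}

\emph{Step 3: iteration.} The density $1$ on $W^i$ is proper at some time. Apply Step 2 to it, then to every $\rho^{(l)}$, and so on. By \eqref{round}, the mass entering the $q$-th round, weighted by $e^{\sigma n}$ at time $n$, is $O((9/10)^q)$. So all the mass is eventually discarded or regenerated. The discarded part lies outside $\Omega^i$ and the regenerated part lies inside. Therefore the regenerated densities sum to $1_{\Omega^i}$, and
\begin{equation}\label{markov}
\nu^i=\sum_{j,\alpha}p^{ij}_\alpha\,\alpha_*\nu^j,\qquad\sum_{j,\alpha}p^{ij}_\alpha e^{\sigma|\alpha|}<\infty.
\end{equation}
If $p^{ij}_\alpha>0$ and $V\in\cN^i$, then by Lemma \ref{common}(a) the curve $V_\alpha$ is within $\eps\lambda^{-n_0}+\eps/2\le\eps$ of $W^j$ over $J^j$. So it contains an element of $\cN^j$.

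The finite stochastic matrix $(\sum_\alpha p^{ij}_\alpha)_{i,j}$ has a recurrent state $i$. Substitute \eqref{markov} into itself until the first return to $i$, concatenating the words. The number of substitutions has exponential tails, so the length of the resulting word has an exponential moment. This gives (a) and (c), with $\nu=\nu^i$, $\cN=\cN^i$ and $W=W^i$. Part (b) is Lemma \ref{common}(b), since $\phi\le\phi_1$ vanishes within $\sqrt\eps$ of the ends of $J$ by Lemma \ref{onestep}. Part (d) holds because $\overline W\subset M$. \qed

\section{Decay of correlations}\label{s:decay}

\subsection{The roof function as an action}

By \eqref{roof},
\[
\tau=r+\chi-\chi\circ T,\qquad r=2mw+m(\xi w-\xi'w'),\qquad\chi=u-w-m\xi w.
\]
We write $r_n$ and $\tau_n$ for Birkhoff sums. For two points with the same itinerary put
\[
\Theta(x,\tilde x)=\sum_{j\ge0}\bigl(r(T^jx)-r(T^j\tilde x)\bigr).
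\]
The series converges by Lemma \ref{hyp}(b), because $r$ is a polynomial in $(x,Tx)$.

\begin{lem}\label{action}
On each $R_k$ we have $dr=3m(\xi\,dw-\xi'\,dw')$. Moreover,
\[
\Theta(x,\tilde x)=3m\,\xi\,(w-\tilde w)+O(|x-\tilde x|^2).
\]
\end{lem}

\begin{proof}
The polynomials $Q_1=\xi+\xi'+aw^2-1$ and $Q_2=(w+w')^2/(8k^2)-\xi'$ vanish on the graph of $T|_{R_k}$ in $\mathbb R^4$. At points of this graph, as covectors of $\mathbb R^4$,
\begin{align*}
dr-3m(\xi\,dw-\xi'dw')&=m\bigl((2-2\xi)\,dw+w\,d\xi+2\xi'dw'-w'd\xi'\bigr)\\
&=m\bigl(w\,dQ_1+(w+w')\,dQ_2\bigr).
\end{align*}
This proves the first statement. Now apply the identity to the vector joining two points of the graph. The Hessians of $r,Q_1,Q_2$ are bounded independently of $k$, so
\[
\Delta r=3m(\xi\,\Delta w-\xi'\Delta w')+O(|x-\tilde x|^2+|Tx-T\tilde x|^2).
\]
Sum along the two orbits. The main terms telescope, and Lemma \ref{hyp}(b) bounds the errors.
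\end{proof}

\subsection{The symbolic model}

Let $Y=\cA^{\mathbb Z}$, with the product measure $\PP$ given by $(p_\alpha)$ and the shift $F$. Let $Y^+$ be the one-sided space. We regard functions on $Y^+$ also as functions on $Y$. By Proposition \ref{renewal}(a), the concatenation $y_0y_1\dots$ has law $\nu$.

Concatenation maps the tower of height $|y_0|$ over $(F,\PP)$ to an ergodic shift-invariant probability measure on $\mathbb N^{\mathbb Z}$. Its one-sided marginal dominates a multiple of $\nu$. On the other hand, averaging Proposition \ref{renewal}(b) over the translates of $W$ shows that $\nu$ is absolutely continuous with respect to the law of the itinerary under $\mu$. That law is ergodic by Theorem \ref{ergodic}. Two ergodic measures that are not mutually singular coincide. So the one-sided laws, and hence the two-sided laws, are equal.

By Lemma \ref{hyp}(a), for almost every $y$ there is thus a unique $\Pi y\in M$ whose two-sided sequence of symbols is the concatenation of $y$, with $y_0$ starting at time $0$. Furthermore,
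\begin{equation}\label{dominated}
\Pi_*\PP\le C\mu,
\end{equation}
and $(y,t)\mapsto\Phi^t\Pi y$ is a measure preserving factor map from the suspension of $F$ with roof function $\varphi(y)=\tau_{|y_0|}(\Pi y)$ onto the flow.

For $h\in\cA^n$ let $p_h$ be the product of the probabilities of its entries. We also write $h$ for the concatenated word, whose length $|h|$ is at least $n$. By Proposition \ref{renewal}(c), $W_h$ contains an element of $\cN$, the graph of a function $\gamma_h$ on $J$. For almost every $y$ this graph has a unique point $x_h(y)$ with itinerary $y_0y_1\dots$. By Proposition \ref{renewal}(b), its coordinate $w_h(y)$ lies in $J'$ and has a distribution with density at most $C$. For $n=0$ we write $x_0(y)\in W$. Note that $T^{|h|}x_0(hy)=x_h(y)$.

Following Sinai's classical reduction, put
\begin{align*}
\bar r(y)&=r_{|y_0|}(x_0(y))+\Theta\bigl(x_{y_0}(Fy),x_0(Fy)\bigr),\\
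\zeta(y)&=\chi(\Pi y)+\Theta(\Pi y,x_0(y)).
\end{align*}
Then $\bar r$ is a function on $Y^+$ with $|\bar r|\le C_2|y_0|$, and $\zeta$ is bounded. Telescoping gives $\varphi=\bar r+\zeta-\zeta\circ F$. For the Birkhoff sums under $F$ it gives
\begin{equation}\label{birkhoff}
\bar r_n(hy)=r_{|h|}(x_0(hy))+\Theta(x_h(y),x_0(y))\qquad(h\in\cA^n).
\end{equation}
There is $\theta<1$, which we take larger than $\theta_0$ and $\lambda^{-1}$, such that
\begin{equation}\label{holder}
\begin{aligned}
|\bar r_n(hy)-\bar r_n(h\tilde y)|&\le C\theta^j&&\text{if }y_i=\tilde y_i\text{ for }0\le i<j,\\
|\zeta(y)-\zeta(\tilde y)|&\le C\theta^j&&\text{if }y_i=\tilde y_i\text{ for }|i|\le j.
\end{aligned}
\end{equation}
Indeed, the $i$-th images of $x_h(y)$ and $x_h(\tilde y)$ are within $C\lambda^{i-j}$ for $-|h|\le i\le j$. The images of $\Pi y$ and $\Pi\tilde y$ are controlled by Lemma \ref{hyp}(a). This handles $r_{|h|}$, the $\frac12$-H\"older function $\chi$, and the first $j/2$ terms of $\Theta$. The remaining terms of $\Theta$ sum to $O(\theta_0^{j/2})$. We extend $\bar r$ to all of $Y^+$ by continuity.

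The source of all cancellation is the following estimate. Its proof is postponed to Subsection \ref{s:technical}.

\begin{prop}\label{osc}
Let $b\in\mathbb R$ with $|b|$ large, and let $\theta^n\le|b|^{-2}$. For any complex numbers $z_h$ with $|z_h|\le1$,
\[
\int\Bigl|\sum_{h\in\cA^n}p_hz_he^{-ib\bar r_n(hy)}\Bigr|\,d\PP(y)\le C|b|^{-1/100}.
\]
\end{prop}

\subsection{Twisted transfer operators}

Give $Y^+$ the metric $\theta^j$, where $j$ is the first index of disagreement. We work on the space of Lipschitz functions, with seminorm $|\phi|_\theta$ and norm $\|\phi\|=\|\phi\|_\infty+|\phi|_\theta$. Define
\[
\cL_s\phi(y)=\sum_{\alpha\in\cA}p_\alpha e^{-s\bar r(\alpha y)}\phi(\alpha y),\qquad\Xi=\Xi(\sigma)=\sum_{\alpha\in\cA}p_\alpha e^{C_2\sigma|\alpha|}.
\]
Then $\Xi(\sigma)\to1$ as $\sigma\to0$. For small $\sigma$ the operators $\cL_s$ are analytic in the strip $|\re s|\le\sigma$. There, by \eqref{holder},
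\begin{equation}\label{LY}
\|\cL_s^n\phi\|_\infty\le\Xi^n\|\phi\|_\infty,\qquad|\cL_s^n\phi|_\theta\le\Xi^n\bigl(C|s|\,\|\phi\|_\infty+\theta^n|\phi|_\theta\bigr).
\end{equation}
For $s=ib$ we can take $\Xi=1$. Since $\PP$ is a product measure, we also have
\begin{equation}\label{upgrade}
\|\cL_{ib}^n\phi\|_\infty\le\|\phi\|_1+\theta^n|\phi|_\theta.
\end{equation}

\begin{prop}\label{resolvent}
For some $\sigma_1>0$, the function $(1-\cL_s)^{-1}$ is analytic on $|\re s|\le\sigma_1$, except for a simple pole at $0$. Its norm there is at most $C|s|^C$ for $|s|\ge1$. For real $s\in(0,\sigma_1]$ the spectral radius of $\cL_s$ is less than $1$.
\end{prop}

\begin{proof}
\emph{Large frequencies.} Let $|b|$ be large, let $n$ be the least integer with $\theta^n\le|b|^{-2}$, and put $\|\phi\|_b=\|\phi\|_\infty+|\phi|_\theta/|b|$. Suppose $\|\phi\|_b\le1$. Then $\phi(hy)$ is within $|b|^{-1}$ of a constant $z_h$, so Proposition \ref{osc} gives $\|\cL_{ib}^n\phi\|_1\le C|b|^{-1/100}$. By \eqref{LY} and \eqref{upgrade}, the same bound holds for $\|\cL_{ib}^{2n}\phi\|_\infty$. One more application of \eqref{LY} gives
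\[
\|\cL_{ib}^{3n}\|_b\le C|b|^{-1/100}.
\]
On a disc of fixed small radius around $ib$, \eqref{LY} gives $\|\cL_s^j\|_b\le|b|^C$ for $j\le3n$. The function $\log\|\cL_s^{3n}\|_b$ is subharmonic. Apply the maximum principle on the left and right halves of the disc. Seen from a point $s$ with imaginary part $b$, the semicircle has harmonic measure $O(|\re s|)$. So at such a point
\[
\log\|\cL_s^{3n}\|_b\le C+\bigl(C|\re s|-\tfrac1{100}\bigr)\log|b|.
\]
Thus $\|\cL_s^{3n}\|_b\le1/2$ if $|\re s|\le\sigma_1$ and $|b|\ge b_0$, for suitable constants $\sigma_1,b_0$. The Neumann series gives the polynomial bound.

\emph{Bounded nonzero frequencies.} By \eqref{LY} and \eqref{upgrade},
\[
\|\cL_{ib}^{2n}\phi\|\le C_b\bigl(\theta^n\|\phi\|+\|\phi\|_1\bigr)\qquad\text{for all }n.
\]
The unit ball of the Lipschitz space is relatively compact in $L^1$. Under these two conditions, Hennion's theorem \cite{H} bounds the essential spectral radius of $\cL_{ib}$ by $\sqrt\theta$. So $1-\cL_{ib}$ is invertible unless $\cL_{ib}\phi=\phi$ for some $\phi\ne0$.

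The operator $\cL_{ib}$ is the $L^2$-adjoint of the isometry $\phi\mapsto e^{ib\bar r}\phi\circ F$. Hence such a $\phi$ satisfies $\phi=e^{ib\bar r}\phi\circ F$, and then $\cL_{ijb}(\phi^j)=\phi^j$ for all $j\ge1$. If $b\ne0$, this contradicts the estimate for large frequencies.

\emph{The origin.} We have $\|\cL_0^n\phi-\int\phi\,d\PP\|\le2\theta^n|\phi|_\theta$. By analytic perturbation theory, for small $|s|$ the operator $\cL_s$ has a simple eigenvalue $1-s\int\bar r\,d\PP+O(s^2)$, and the rest of its spectrum lies in a disc of radius less than $1$. Here $\int\bar r\,d\PP=\int\varphi\,d\PP>0$. The proposition follows by compactness, after decreasing $\sigma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\int f\,d\tilde\mu=0$ and $\|f\|_\eta,\|g\|_\eta\le1$. Let $\hat\cC$ be the Laplace transform of $\cC=\cC_{f,g}$. Put
\begin{align*}
f^s(y)&=e^{-s\zeta(y)}\int_0^{\varphi(y)}e^{st}f(\Phi^t\Pi y)\,dt,\\
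g^s(y)&=e^{s\zeta(y)}\int_0^{\varphi(y)}e^{-st}g(\Phi^t\Pi y)\,dt.
\end{align*}
Splitting the time axis at the returns to $Y$, we get for $\re s>0$
\begin{equation}\label{laplace}
\hat\cC(s)\int\varphi\,d\PP=H_0(s)+\sum_{n\ge1}\int e^{-s\bar r_n}f^s\cdot g^s\circ F^n\,d\PP.
\end{equation}
Here $H_0$ is the contribution of the times before the first return. Since $\varphi\le C|y_0|$, it is analytic and bounded in a strip $|\re s|\le\sigma$.

Let $\theta_1=\theta^\eta$, and take $\sigma\le\sigma_1$ small, so that in particular $\theta_1\Xi<1$. If $y_i=\tilde y_i$ for $|i|\le j$, then $|T^i\Pi y-T^i\Pi\tilde y|\le C\theta_0^j$ for $0\le i\le|y_0|$. By \eqref{roof}, \eqref{holder} and the definition of $\|f\|_\eta$, the difference $f^s(y)-f^s(\tilde y)$ is then bounded in the strip by
\begin{equation}\label{pieces}
C(1+|s|)\,\theta_1^j\,|y_0|^2e^{C\sigma|y_0|}.
\end{equation}
Take differences of successive conditional expectations. This gives $f^s=\sum_{j\ge0}f^s_j$, where $f^s_j$ depends only on $y_{-j},\dots,y_j$, is analytic in $s$, and is bounded by \eqref{pieces}. Decompose $g^s=\sum_{l\ge0}g^s_l$ in the same way, and insert both series into \eqref{laplace}.

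By independence, the term with indices $n,j,l$ is bounded by $C(1+|s|)^2\theta_1^{j+l}\Xi^n$. So the terms with $n\le j+l$ sum to a function $H_1(s)=O((1+|s|)^2)$ that is analytic in the strip.

If $n=j+1+i+l$ with $i\ge0$, the term equals $\int\cL_s^i\phi^s_j\cdot\psi^s_l\,d\PP$, where
\begin{gather*}
\phi^s_j(y)=\sum_{h\in\cA^{j+1}}p_he^{-s\bar r_{j+1}(hy)}\,\mathbb E\bigl(f^s_j\mid(y_0,\dots,y_j)=h\bigr),\\
\psi^s_l=e^{-s\bar r_l}\,g^s_l\circ F^l.
\end{gather*}
These are functions on $Y^+$, and they satisfy
\[
\|\phi^s_j\|\le C(1+|s|)^2(\theta_1\Xi)^j,\qquad\|\psi^s_l\|_1\le C(1+|s|)(\theta_1\Xi)^l.
\]
For $0<\re s\le\sigma$ the sum over $i,j,l$ converges absolutely, because $|\cL_s^i\phi|\le\|\phi\|_\infty\cL_{\re s}^i1$. Therefore
\[
\hat\cC(s)\int\varphi\,d\PP=H_0(s)+H_1(s)+\int(1-\cL_s)^{-1}\Bigl(\sum_j\phi^s_j\Bigr)\cdot\sum_l\psi^s_l\,d\PP.
\]
By Proposition \ref{resolvent}, $\hat\cC$ extends to the strip with at most a simple pole at $0$. The residue is $\lim_{s\downarrow0}s\hat\cC(s)$, which vanishes by ergodicity. Using the maximum principle near $0$, we obtain $|\hat\cC(s)|\le C(1+|s|)^Q$ in the strip, with $C,Q$ independent of $f,g$.

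Extend $\cC$ by zero to $t<0$. Let $\cC_\eps$ be its convolution with $\eps^{-1}\varrho(t/\eps)$, where $0<\eps\le1$ and $\varrho$ is a smooth probability density supported in $(0,1)$. The Laplace transform of $\cC_\eps$ is $\hat\cC(s)\hat\varrho(\eps s)$, and $|\hat\varrho(\eps s)|\le C(1+\eps|s|)^{-Q-2}$ in the strip. Moving the line of inversion to $\re s=-\sigma$ gives $|\cC_\eps(t)|\le C\eps^{-Q-1}e^{-\sigma t}$.

The definition of $\|g\|_\eta$ implies $\|g\circ\Phi^t-g\|_{L^1(\tilde\mu)}\le Ct^\eta$ for $0\le t\le1$. Hence $|\cC(t)-\cC_\eps(t)|\le C\eps^\eta$ for $t\ge1$. The choice $\eps=e^{-\sigma t/(2Q+2)}$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{osc}}\label{s:technical}

Divide $J'$ into intervals $I$ of a common length $\ell\in[\frac12|b|^{-0.3},|b|^{-0.3}]$, and put $\delta=|b|^{-0.55}$. Then $\theta^n\ll\ell^2\ll\delta\ll\ell$. Let $\Gamma_h$ be a primitive of $\gamma_h$.

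\emph{Step 1: two curves.} Let $h,\tilde h\in\cA^n$ and $\psi=\gamma_h-\gamma_{\tilde h}$. If $\psi$ has a zero in $J$, then $h$ and $\tilde h$ end with the same $n$ symbols, since the sets $D_\omega$, $|\omega|=n$, are disjoint. In that case $|\psi|\le C\theta^n$ on $J$, by Lemma \ref{hyp}(a). Otherwise $|\psi|$ is a positive bounded function on $J$ with bounded second derivative. Taylor's formula with step $c\sqrt{|\psi|}$ then gives $|\dot\psi|\le C\sqrt{|\psi|}$ on $J'$. In both cases
\begin{equation}\label{parallel}
\max_I|\psi|\le2\min_I|\psi|+C\ell^2.
\end{equation}
Call $h,\tilde h$ \emph{close over $I$} if $\min_I|\psi|<\ell^2$. If they are not close, we are in the second case, and integration by parts gives
\begin{equation}\label{vdc}
\Bigl|\int_Ie^{3imb(\Gamma_h-\Gamma_{\tilde h})}dw\Bigr|\le\frac C{|b|}\Bigl(\frac1{\min_I|\psi|}+\int_I\frac{|\dot\psi|}{\psi^2}\,dw\Bigr)\le\frac C{|b|\ell^2}.
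\end{equation}

\emph{Step 2: the phase.} Integrate the identity of Lemma \ref{action} along $W\cap R_h$, which has length $O(\lambda^{-n})$. We get
\[
r_{|h|}(x_0(hy))=c_h-3m\Gamma_h(w_h(y))+O(\theta^n),
\]
with $c_h$ independent of $y$. Write $x=x_h(y)$ and $\tilde x=x_{\tilde h}(y)$, with coordinates $w$ and $\tilde w$. By Lemma \ref{action},
\[
\Theta(x,\tilde x)=3m\bigl(\Gamma_h(w)-\Gamma_h(\tilde w)\bigr)+O(|x-\tilde x|^2).
\]
Thus \eqref{birkhoff} gives
\begin{equation}\label{phase}
\bar r_n(hy)-\bar r_n(\tilde hy)=c_h-c_{\tilde h}-3m(\Gamma_h-\Gamma_{\tilde h})(\tilde w)+O(|x-\tilde x|^2+\theta^n).
\end{equation}
Multiply \eqref{twocurves} by $\Delta w$ and use $\Delta\xi'\Delta w\ge0$ from Lemma \ref{hyp}(b). This gives $|\Delta w|\le|\psi(\tilde w)|/\beta_0$. By symmetry,
\begin{equation}\label{near}
|x-\tilde x|\le C\min\bigl(|\psi(w)|,|\psi(\tilde w)|\bigr).
\end{equation}

\emph{Step 3: few curves are close.} Insert $1=\sum_I1_{\{w_h(y)\in I\}}$ into the $h$-th term of the sum to be estimated. Call $h$ \emph{heavy over $I$} if $\PP(w_h\in I)\ge|b|^{-0.01}\ell$. The pairs $(h,I)$ that are not heavy contribute at most $C|b|^{-0.01}$ to the integral, and we drop them. For all $h$ and $I$ we claim that
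\begin{equation}\label{nonconc}
\sum\bigl\{p_{\tilde h}:\ \tilde h\text{ is heavy and close to }h\text{ over }I\bigr\}\le C|b|^{0.01}\ell^2.
\end{equation}
Indeed, for these $\tilde h$ the events
\[
\{y\in Y:(y_{-n},\dots,y_{-1})=\tilde h,\ w_{\tilde h}(y)\in I\}
\]
are disjoint and have probability at least $p_{\tilde h}|b|^{-0.01}\ell$. On such an event $\Pi y$ is within $C\theta^n$ of $x_{\tilde h}(y)$, by Lemma \ref{hyp}(a). By \eqref{parallel} it is then within $C\ell^2$ of the graph of $\gamma_h|_I$. This neighbourhood has area $O(\ell^3)$, so \eqref{dominated} proves the claim.

\emph{Step 4: groups.} For each $I$, divide the range of $\xi$ into $O(1/\delta)$ intervals of length $\delta$. Sort the heavy $h$ into groups $\cG$ according to the value of $\gamma_h$ at the midpoint of $I$. Let $p_\cG=\sum_{h\in\cG}p_h$, and choose a representative $h_*$ in each group.

By \eqref{parallel}, $|\gamma_h-\gamma_{h_*}|\le C\delta$ on $I$ for $h\in\cG$. By \eqref{near}, $|x_h(y)-x_{h_*}(y)|\le C\delta$ as soon as one of $w_h(y)$, $w_{h_*}(y)$ lies in $I$. Since $w_{h_*}$ has a bounded density, the events $\{w_h\in I\}$ and $\{w_{h_*}\in I\}$ differ by a set of probability $O(\delta)$. We replace the first event by the second, at a total cost of $O(\delta/\ell)=O(|b|^{-0.25})$.

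Next we apply \eqref{phase} with $\tilde h=h_*$ and drop its error term, at a total cost of $O(|b|\delta^2)=O(|b|^{-0.1})$. Up to a common factor of modulus one, the sum over $\cG$ has now become $1_I(w)\Sigma_\cG(w)$, evaluated at $w=w_{h_*}(y)$, where
\[
\Sigma_\cG(w)=\sum_{h\in\cG}p_hz_he^{-ibc_h}e^{3imb\Gamma_h(w)}.
\]
Using the bounded density of $w_{h_*}$ once more, it remains to estimate $\sum_I\sum_\cG\int_I|\Sigma_\cG|\,dw$. In these integrals $w$ ranges over a whole interval, so the gaps in the support of $w_{h_*}$ play no role.

\emph{Step 5: orthogonality.} Expand $|\Sigma_\cG|^2$. Use \eqref{nonconc} for the close pairs and \eqref{vdc} for the others. This gives
\[
\int_I|\Sigma_\cG|^2dw\le C\ell\Bigl(p_\cG|b|^{0.01}\ell^2+\frac{p_\cG^2}{|b|\ell^3}\Bigr).
\]
For each $I$ we have $\sum_\cG p_\cG\le1$ and $\sum_\cG\sqrt{p_\cG}\le C\delta^{-1/2}$. By the Cauchy--Schwarz inequality,
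\[
\sum_I\sum_\cG\int_I|\Sigma_\cG|\,dw\le C\Bigl(|b|^{0.005}\ell\,\delta^{-1/2}+(|b|\ell^3)^{-1/2}\Bigr)\le C|b|^{-0.02}.
\]
Adding the errors from Steps 3 and 4 proves the proposition. \qed

\section{Sharpness of results}\label{s:sharp}

The obstruction for $m<1/2$ is a linearly stable periodic orbit, whose existence is well known, see \cite{CW}.

\begin{proof}[Proof of Theorem \ref{sharp}]
If $m=1/2$, the balls exchange their energies when they collide. So the product of the two energies is a nonconstant first integral.

Let $m\ne1/2$, and define $x_*$ by $u=w=(3m-2m^2)^{-1/2}$. At this point $\xi'=\xi$ and $U=\sqrt{2m}\,u$, so $x_*\in R_1$ and $Tx_*=x_*$. By \eqref{diff}, $DT(x_*)$ has determinant $1$ and trace $-(2+4a)$. Fix a small neighbourhood $\mathcal O$ of $x_*$. Since $T$ is smooth there, a point within $\eps$ of $x_*$ stays in $\mathcal O$ for at least $c|\log\eps|$ iterations.

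If $m<1/2$, then $-1<a<0$, so $DT(x_*)$ is an isometry of some norm. In that norm $|Tx-x_*|\le|x-x_*|+C|x-x_*|^2$. So in this case the point stays in $\mathcal O$ for at least $c/\eps$ iterations.

Let $g\ge0$ be a nonzero smooth function, supported in a collision-free flow box over a set disjoint from $\mathcal O$. In the suspension coordinates put $f(x,t)=f_1((x-x_*)/\eps)f_2(t)$. Here $f_1,f_2\ge0$ are fixed bump functions, supported in the unit disc and in $(0,t_0(x_*))$. The Lipschitz norms of $f$ and of each of its derivatives along the flow are $O(1/\eps)$, and $\int f\,d\tilde\mu=c\eps^2$.

We have $f\cdot g\circ\Phi^t=0$ for $0\le t\le c|\log\eps|$, and if $m<1/2$ even for $0\le t\le c/\eps$. At these times $|\cC_{\eps f,g}(t)|\ge c\eps^3$. Both lower bounds follow. The norms that define rapid mixing in \cite{BNV} are H\"older norms of finitely many derivatives along the flow. They stay bounded on $\eps f$, so rapid mixing fails for $m<1/2$.
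\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{hyp}]
By \eqref{diff}, differences are transformed forwards and backwards by the matrices
\[
-\begin{pmatrix}1&A\\B&1+AB\end{pmatrix}\qquad\text{and}\qquad-\begin{pmatrix}1+AB&-A\\-B&1\end{pmatrix}.
\]
The first preserves the cone $\Delta\xi\,\Delta w\ge0$, and the second preserves the cone $\Delta\xi\,\Delta w\le0$. On its cone, each expands the $\ell^1$ norm by a factor of at least $1+\min(A,1)$. By \eqref{size}, one of any two consecutive values of $A$ is at least $2a/3$. So differences grow exponentially forwards in the first cone and backwards in the second. Since $M$ is bounded, (a) follows.

In (b), a nonzero difference can never enter the first cone, which gives the contraction. If we had $\Delta\xi'\Delta w<0$, then $\Delta\xi'\Delta w'=B(\Delta\xi')^2-\Delta\xi'\Delta w>0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{curves}]
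The set $W\cap R_k$ is connected, because $\kappa$ is monotone along $W$. Along it, $d\xi'=-\beta\,dw$ and $dw'=-(1+B\beta)\,dw$, where $B=2k/u'=4k^2/(w+w')$. This gives the statements about $\Lambda_k$. It also shows that $W_k$ is a graph with slope $\dot\gamma_1=(B+1/\beta)^{-1}\in[0,1]$.

If $w'\ge1/3$, then $\dot\gamma_1+2aw'\ge2a/3$. If $w'<1/3$, then $w>1/3$ and $\beta\ge2a/3$. In that case $|U'-u'|<1/3$ forces $u'>2/3$, so $B=(w+w')/u'^2\le C$ and $\dot\gamma_1\ge c$. These bounds depend only on $m$, and they fix $\beta_0\le1$.

By \eqref{size} we have $|dB/dw'|\le\frac32B$. Also $|d\beta/dw'|\le(C_0+2a)/\Lambda_k$. As $\dot\gamma_1\le1/B$ and $\dot\gamma_1/\beta=1/\Lambda_k$, we get
\[
|\ddot\gamma_1|\le\tfrac32+(C_0+2a)\lambda^{-3}\le C_0
\]
for large $C_0$. The same bounds give $|d\log\Lambda_k/dw'|\le C$. The statement for words follows by summing a geometric series.
\end{proof}

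\begin{proof}[Proof of Lemma \ref{obs}]
Let $x,\tilde x\in R_k$ and $d=|x-\tilde x|+|Tx-T\tilde x|$. The quantities $u$, $\tau$ and $wt_0=q_2$ differ at the two points by $O(\sqrt d)$. The bound for $\tau$ proves the statement about $C^{1,\eta}$.

For $0\le t<\tau$ the velocities are
\begin{align*}
v_1(t)&=u-t-2(1-m)w\,1_{\{t>t_0\}}+2u'\sum_{j=1}^{k-1}1_{\{t>\tau-2ju'\}},\\
v_2(t)&=u-w-t+2mw\,1_{\{t>t_0\}}.
\end{align*}
We have $w|\Delta t_0|\le|\Delta(wt_0)|+C|\Delta w|\le C\sqrt d$. By \eqref{size}, $2ku'\le C$ and $2k|\Delta u'|\le Cd$. Hence the velocities along the two orbits differ by $O(\sqrt d)$ in $L^1$ on their common time interval. By integration, so do the positions. The formulas also show that positions and velocities have uniformly bounded variation on $[0,\tau)$. So a time shift by $t$ changes them by $O(|t|)$ in $L^1$. For a $2\eta$-H\"older function, both required bounds now follow from Jensen's inequality.
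\end{proof}

\end{document}
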